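\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title{Symplectic uniqueness of weighted projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the symplectic analog of Yau's uniqueness theorem for almost all weighted projective planes. If the minimal resolution of $\CP(a,b,c)$ has at least twelve exceptional curves, then every symplectic orbifold with isolated singularities that is homeomorphic to $\CP(a,b,c)$ is symplectomorphic to it, up to scale. Nothing is assumed about the smooth structure or the sign of the canonical class. The proof combines the correction-term form of Donaldson's theorem with a descent on exceptional spheres, which shows that no isometry between symplectic $4$-manifolds with $b_1=0$, $b_2^+=1$ and $b_2^-\geq12$ can preserve the canonical class and reverse the symplectic class. As an application, we recognize $\CP^2$ among symplectic homology projective planes by a single Lagrangian pinwheel.
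\end{abstract}

\maketitle

\section{Introduction}

A \emph{symplectic $\Q$-homology $\CP^2$} is a closed effective symplectic $4$-orbifold $(X,\omega)$ with isolated singularities and the rational homology of $\CP^2$. We write $X^0$ for its smooth locus and $K_X$ for its canonical class. The basic examples are the weighted projective planes $\CP(a,b,c)$ with their toric K\"ahler forms. Throughout, $a,b,c$ are pairwise relatively prime positive integers.

Yau \cite{Yau} proved that a complex surface homeomorphic to $\CP^2$ is biholomorphic to it. The corresponding symplectic statement is a long-standing open problem. It holds if $K_X\cdot[\omega]<0$ \cite{McDuff,Taubes,Liu,Ohta-Ono}, so the difficulty is to exclude the opposite sign. For the blow-ups of $\CP^2$ at two or more points the statement is false; see \cite{Akhmedov-Park}. In this paper we consider the problem for weighted projective planes.

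\begin{question}[Symplectic Yau problem]\label{q:Yau}
Let $X$ be a symplectic $\Q$-homology $\CP^2$ homeomorphic to $\CP(a,b,c)$. Is $X$ symplectomorphic to $\CP(a,b,c)$, up to scale?
\end{question}

This question is a test case for the orbifold Bogomolov--Miyaoka--Yau (BMY) inequality outside algebraic geometry, a theme that goes back to Koll\'ar \cite{Kollar}. Jo and Park \cite[Question 1.8]{Jo-Park} ask whether $K_X^2\leq3e_{\mathrm{orb}}(X)$ for every symplectic $\Q$-homology $\CP^2$ with $K_X\cdot[\omega]\geq0$. If $X$ has the singularities of $\CP(a,b,c)\neq\CP^2$, then
\[
K_X^2-3e_{\mathrm{orb}}(X)=\frac{(a+b+c)^2-3(ab+bc+ca)}{abc}>0.
\]
For these singularity types, their question therefore asks whether $K_X\cdot[\omega]$ must be negative.

The closest earlier work is that of Li and Ning \cite{Li-Ning}, who prove a Torelli-type theorem for resolutions of weighted projective planes and characterize them by affine rulings. They work in symplectic log Kodaira dimension $-\infty$, so negativity is part of their setting. Chen developed pseudoholomorphic curves in $4$-orbifolds \cite{Chen-2004}, and has recently studied the symmetries of a hypothetical exotic symplectic $\CP^2$ through its quotient orbifolds \cite{Chen-2026}. To our knowledge, Question \ref{q:Yau} has not been answered for any triple of weights.

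Let $N(a,b,c)$ be the number of exceptional curves in the minimal resolution of $\CP(a,b,c)$. Our main result answers the question whenever this number is at least twelve.

\begin{theorem}\label{thm:Yau}
Suppose that $N(a,b,c)\geq12$. Let $X$ be a symplectic $\Q$-homology $\CP^2$ with $H_1(X^0;\Z)=0$ and with the same singularity types as $\CP(a,b,c)$. Then $X$ is symplectomorphic to $\CP(a,b,c)$, up to scale. In particular, this holds for every symplectic $\Q$-homology $\CP^2$ homeomorphic to $\CP(a,b,c)$.
\end{theorem}

The hypothesis holds for a set of weights of density one (Remark \ref{rmk:density}). For example, it holds for $\CP(a,b,a+b)$ with $a+b\geq13$, which has a singular point of type $A_{a+b-1}$. For all the singularity types covered by Theorem \ref{thm:Yau}, the question of Jo and Park has an affirmative answer. We do not settle the cases $N(a,b,c)\leq11$, which include $\CP^2$ itself.

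The sign of the canonical class is controlled by a general statement about smooth symplectic manifolds. For a closed symplectic $4$-manifold $(M,\omega)$ with $b_2^+=1$, put $H(M)=H^2(M;\Z)/\mathrm{torsion}$. A class in $H(M)$ is \emph{exceptional} if it is Poincar\'e dual to an embedded symplectic sphere of square $-1$. A class $x\in H^2(M;\mathbb{R})$ is \emph{positive} if $x^2>0$, $x\cdot[\omega]>0$, and $x\cdot E>0$ for every exceptional class $E$. For instance, $[\omega]$ is positive.

\begin{theorem}\label{thm:descent}
For $i=0,1$, let $M_i$ be a closed symplectic $4$-manifold with $b_1=0$, $b_2^+=1$ and $b_2^-\geq12$, with canonical class $K_i$, and let $x_i$ be a positive class on $M_i$. Then there is no isometry $\varphi\colon H(M_0)\to H(M_1)$ such that
\[
\varphi(K_0)=K_1\quad\text{and}\quad\varphi(x_0)=-x_1.
\]
\end{theorem}

The number $12$ in Theorem \ref{thm:descent} is optimal (Example \ref{ex:sharp}).

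The proof of Theorem \ref{thm:Yau} has three steps. Let $M$ and $Y$ be the minimal resolutions of $X$ and $\CP(a,b,c)$. First, we attach to $X$ a Riemann--Roch function $\chi_X\colon\Z\to\Z$ and show that it is nonnegative. This is a twisted form of the constraint that Jo, Park and Park \cite{JPP} obtained from Donaldson's theorem and the canonical $\mathrm{spin}^c$ structure. An averaging argument then identifies $\chi_X$ with the Hilbert function of $\CP(a,b,c)$, up to the sign of the variable. This yields an isometry $H(Y)\to H(M)$ matching the canonical classes and the exceptional curves. Second, Theorem \ref{thm:descent} shows that this isometry cannot reverse the positive cone, so $K_X\cdot[\omega]<0$. Third, we complete the exceptional curves of $M$ to an anticanonical cycle of spheres and apply a theorem of Li, Min and Ning \cite{LMN} to make $M$ toric. The last step is close in spirit to \cite{Li-Ning}.

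We give two applications. In the first, the contact structure is not assumed to be standard.

\begin{corollary}\label{cor:Reeb}
Suppose that $N(a,b,c)\geq12$. Let $\alpha$ be a contact form on $S^5$ whose Reeb flow is topologically conjugate to the linear flow $(e^{2\pi iat}z_1,e^{2\pi ibt}z_2,e^{2\pi ict}z_3)$. Then $(S^5,\alpha)$ is strictly contactomorphic to the boundary of an ellipsoid in $\mathbb{C}^3$.
\end{corollary}

The second concerns the smooth case of Question \ref{q:Yau}. Evans and Smith \cite{Evans-Smith} determined the types $(p,q)$ of the Lagrangian pinwheels in $\CP^2$. The integers $p$ that occur are exactly the Markov numbers. All but finitely many of these pinwheels characterize $\CP^2$.

\begin{corollary}\label{cor:pinwheel}
Let $Z$ be a closed symplectic $4$-manifold with the integral homology of $\CP^2$. Suppose that $Z$ contains a Lagrangian pinwheel of a type $(p,q)$ that occurs in $\CP^2$, with $p>34$. Then $Z$ is symplectomorphic to $\CP^2$, up to scale.
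\end{corollary}

\subsection*{Organization of the paper}
Section \ref{sec:curves} collects what we need about pseudoholomorphic curves and resolutions. Section \ref{sec:RR} introduces the Riemann--Roch function and constructs the isometry. Theorem \ref{thm:descent} is proved in Section \ref{sec:descent}, Theorem \ref{thm:Yau} in Section \ref{sec:Yau}, and the two corollaries in Section \ref{sec:applications}.

\section{Pseudoholomorphic curves and symplectic resolutions}\label{sec:curves}

We identify curves with their Poincar\'e dual classes. All almost complex structures are compatible with the symplectic form.

\subsection{Effective classes}
Let $(M,\omega)$ be a closed symplectic $4$-manifold with $b_1=0$, $b_2^+=1$ and canonical class $K$. Then $K^2=9-b_2^-$. For $L\in H(M)$, put
\[
\chi(L)=1+\tfrac12L\cdot(L-K).
\]
We call $L$ \emph{$J$-effective} if it is a sum of classes of irreducible $J$-holomorphic curves. Repetitions and the empty sum are allowed. Besides positivity of intersections, we use the following known results.

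\begin{theorem}\label{thm:curves}
Let $M$ be as above.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\chi(L)\geq1$, then for every $J$ either $L$ or $K-L$ is $J$-effective.
\item An exceptional class is $J$-effective for every $J$. If $K^2<0$, then $M$ has an exceptional class.
\item An irreducible $J$-holomorphic curve $A$ satisfies $A^2+K\cdot A\geq-2$, with equality only if it is an embedded sphere.
\item If $J$ is generic on an open set $U$, then every irreducible $J$-holomorphic curve $A$ meeting $U$ satisfies $\chi(A)\geq1$.
\end{enumerate}
\end{theorem}

Part (a) combines the wall-crossing formula \cite{KM,Li-Liu} with Taubes' existence theorem \cite{Taubes}. Part (b) is due to McDuff \cite{McDuff} and Liu \cite{Liu}. Part (c) is the adjunction inequality \cite{MS}. For (d), transversality gives $g-1-K\cdot A\geq0$ for a simple curve of genus $g$, while adjunction gives $2g-2\leq A^2+K\cdot A$.

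\begin{lemma}\label{lem:generic}
Let $J$ be generic on $M$, and let $A$ be an irreducible $J$-holomorphic curve. Then either $A^2\geq0$ or $A$ is exceptional. In both cases, $x\cdot A>0$ for every positive class $x$.
\end{lemma}

\begin{proof}
By (c) and (d), we have $A^2+K\cdot A\geq-2$ and $A^2-K\cdot A\geq0$. If $A^2<0$, then both are equalities, so $A$ is an embedded sphere of square $-1$, and $x\cdot A>0$ by definition. If $A^2\geq0$, then $A$ lies in the closure of the component of $\{y:y^2>0\}$ containing $[\omega]$ and $x$, because $[\omega]\cdot A>0$. Since $b_2^+=1$, it follows that $x\cdot A>0$.
\end{proof}

\subsection{Minimal resolutions}\label{subsec:resolution}
Let $X$ be a symplectic $\Q$-homology $\CP^2$. Each singular point has a Darboux chart modeled on $\mathbb{C}^2/G$ with $G\subset U(2)$. Inserting the minimal resolutions of these models gives a closed symplectic manifold $(M,\omega)$; see \cite{CFM} and \cite[Section 2]{Jo-Park}. The exceptional set
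\[
D=C_1\cup\dots\cup C_N
\]
is a union of spheres with $C_i^2\leq-2$, and it is holomorphic for some $J$. We have $b_1(M)=0$, $b_2^+(M)=1$ and $b_2^-(M)=N$. If $G$ is cyclic, the local model is toric with a wedge as its moment image, and we resolve it by small symplectic cuts at the corner of the wedge.

Let $\Lambda\subset H(M)$ be the negative definite lattice spanned by the $C_i$. Let $v$ be the generator of $\Lambda^\perp\cong\Z$ with $v\cdot[\omega]>0$. It is a positive multiple of the pullback of the symplectic class of $X$, so $K\cdot v$ has the sign of $K_X\cdot[\omega]$.

\begin{lemma}\label{lem:v}
If $D$ is $J$-holomorphic, then $v\cdot A>0$ for every irreducible $J$-holomorphic curve $A\not\subset D$. Moreover, $v$ is a positive class.
\end{lemma}

\begin{proof}
Write $[\omega]=sv-\sum\delta_iC_i$, where $s>0$. Then $(\sum\delta_iC_i)\cdot C_j<0$ for all $j$. The matrix $(C_i\cdot C_j)$ is negative definite with nonnegative off-diagonal entries, so every $\delta_i$ is nonnegative. Hence
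\[
s\,v\cdot A=[\omega]\cdot A+\sum\delta_i\,C_i\cdot A>0.
\]
An exceptional class $E$ is $J$-effective. Since $K\cdot E=-1$ and $K\cdot C_i\geq0$, one of its components is not contained in $D$. Thus $v\cdot E>0$.
\end{proof}

The proof of the first assertion applies equally to non-minimal resolutions.

\section{The Riemann--Roch function}\label{sec:RR}

In this section, $X$ is a symplectic $\Q$-homology $\CP^2$ with cyclic singularities and $H_1(X^0;\Z)=0$. Let $\Delta=|\Lambda^*/\Lambda|$ be the product of the orders of its singular points.

\subsection{Definition and nonnegativity}
We have $H_1(M;\Z)=0$. The restriction $H^2(M;\Z)\to H^2(D;\Z)=\Lambda^*$ is onto, because $H^3(M,D;\Z)\cong H_1(X^0;\Z)=0$. Hence $\Lambda$ is primitive, and $L\mapsto L\cdot v$ identifies $H(M)/\Lambda$ with $\Z$. A class $L$ with $L\cdot v=1$ therefore restricts to a well-defined generator $h$ of $\Lambda^*/\Lambda$. Since $v$ is primitive, the order of $h$ is $v^2$. Thus $v^2=\Delta$ and
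\begin{equation}\label{eq:gluing}
H(M)=\Bigl\{\tfrac{t}{\Delta}v+l\ :\ t\in\Z,\ l\in\Lambda^*,\ l\equiv th \bmod\Lambda\Bigr\}.
\end{equation}
In particular,
\begin{equation}\label{eq:K}
K=\tfrac{k}{\Delta}v+\kappa,\qquad\kappa\equiv kh\bmod\Lambda,\qquad\tfrac{k^2}{\Delta}=9-N-\kappa^2,
\end{equation}
where $k=K\cdot v$, and $\kappa\in\Lambda^*$ is determined by $\kappa\cdot C_i=-C_i^2-2$.

Define the \emph{Riemann--Roch function} of $X$ by $\chi_X(t)=\max\{\chi(L):L\cdot v=t\}$. By \eqref{eq:gluing},
\begin{equation}\label{eq:RR}
\chi_X(t)=1+\frac{t(t-k)}{2\Delta}+\gamma(th),\qquad\text{where}\quad\gamma(\xi)=\max_{l\in\xi}\tfrac12\,l\cdot(l-\kappa)\quad(\xi\in\Lambda^*/\Lambda).
\end{equation}
The singularity types determine $\Lambda$, $\kappa$, $\gamma$ and $|k|$. The remaining data are the generator $h$ and the sign of $k$.

\begin{proposition}\label{prop:nonnegative}
We have $\chi_X(t)\geq0$ for every $t\in\Z$.
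\end{proposition}

\begin{proof}
Let $V$ be the union of the linear plumbings around $D$, and let $W=M\setminus\operatorname{int}V$. For $L\cdot v=t$, put $\theta=2L-K$, and write $\theta_W$, $\theta_V$ for its restrictions. Then
\[
8\chi(L)=\theta^2+N-1=(\theta_W^2-1)+(\theta_V^2+N).
\]
Let $\mathfrak{s}$ be the $\mathrm{spin}^c$ structure with first Chern class $\theta$, and let $d$ be the sum of its Heegaard Floer correction terms on the components of $\partial V$. As $L$ varies in its coset modulo $\Lambda$, the restriction $\mathfrak{s}|_W$ is fixed, while $\mathfrak{s}|_V$ runs through all extensions of $\mathfrak{s}|_{\partial V}$. By \cite[Corollary 1.5]{OS-plumbed}, the maximum of $\theta_V^2+N$ over these extensions is $4d$.

On the other hand, $-W$ is negative definite with $b_2=1$ and oriented boundary $\partial V$. After deleting arcs to make the boundary connected, the inequality $c_1^2+b_2\leq4d$ of \cite[Theorem 9.6]{OS-graded} gives $-\theta_W^2+1\leq4d$. Hence $8\chi_X(t)=\theta_W^2-1+4d\geq0$.
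\end{proof}

\begin{remark}
In \cite{JPP}, the manifold $-W$ is closed up with the dual plumbings, and Donaldson's theorem is applied to the canonical $\mathrm{spin}^c$ structure. The characteristic vector found there has norm exceeding the rank by $8$, which corresponds to $\chi_X(0)=1$. Here we use all twists of that $\mathrm{spin}^c$ structure at once.
\end{remark}

\subsection{Comparison with the weighted projective plane}
Let $S=\CP(a,b,c)$, let $\pi\colon Y\to S$ be its minimal resolution, and put $m=a+b+c$. For $S$ we have $\Delta=abc$, $v_Y=\pi^*\mathcal{O}_S(\Delta)$ and $k=-m$. We denote its generator by $h_S$. Consider the polynomial
\[
\Phi(x)=\frac{(1-x^a)(1-x^b)(1-x^c)}{(1-x)^3}=\sum_{j=0}^{m-3}\Phi_jx^j.
\]
All its coefficients $\Phi_j$ are positive, and its roots are simple.

\begin{lemma}\label{lem:Hilbert}
We have $\chi_S(t)=0$ for $-m<t<0$. Moreover, there are constants $\alpha_\zeta$ such that
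\[
\gamma(th_S)=\alpha_1+\sum_{\Phi(\zeta)=0}\alpha_\zeta\,\zeta^{-t}\qquad(t\in\Z).
\]
If $\zeta^a=1$ and $\zeta\neq1$, then $\alpha_\zeta^{-1}=a(1-\zeta^b)(1-\zeta^c)$, and similarly for the other weights.
\end{lemma}

\begin{proof}
Let $L$ be a line bundle on $Y$ with $L\cdot v_Y=t$. Then $\pi_*L$ is a subsheaf of $\mathcal{O}_S(t)$ of finite colength, and $R^1\pi_*L$ has finite length. Thus $\chi(L)\leq\chi(S,\mathcal{O}_S(t))$. Since the singularities are rational, $L=\pi^*\mathcal{O}_S(t)/\mathrm{torsion}$ is a line bundle with $\pi_*L=\mathcal{O}_S(t)$ and $R^1\pi_*L=0$ \cite{Esnault}. Therefore $\chi_S(t)=\chi(S,\mathcal{O}_S(t))$.

For $t>-m$, the higher cohomology of $\mathcal{O}_S(t)$ vanishes \cite{Dolgachev}, so $\chi_S(t)$ is the coefficient of $x^t$ in
\[
\frac{1}{(1-x^a)(1-x^b)(1-x^c)}=\frac1{(1-x)^3\Phi(x)}.
\]
This proves the first assertion. By partial fractions, for $t\geq0$ this coefficient is a polynomial in $t$ plus $\sum_{\Phi(\zeta)=0}\alpha_\zeta\zeta^{-t}$, with $\alpha_\zeta$ as stated. Since $\gamma(th_S)$ is periodic, the second assertion follows from \eqref{eq:RR}.
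\end{proof}

\begin{proposition}\label{prop:isometry}
Suppose that $X$ has the same singularity types as $S$. Then $k=-\epsilon m$ for some $\epsilon\in\{\pm1\}$. One can identify the Darboux charts at the singular points of $S$ and $X$ so that there is an isometry $\varphi\colon H(Y)\to H(M)$ with
\[
\varphi(C_i)=C_i\quad(1\leq i\leq N),\qquad\varphi(K_Y)=K_M,\qquad\varphi(v_Y)=\epsilon v_M.
\]
\end{proposition}

\begin{proof}
Start with any identification of the toric charts. It identifies $\Lambda$, $\kappa$ and $\gamma$ for the two orbifolds, and \eqref{eq:K} gives $k=-\epsilon m$. Write $h=\epsilon\lambda h_S$ with $\lambda$ a unit modulo $\Delta$. Comparing the two expressions for $\kappa$ modulo $\Lambda$, we obtain
\begin{equation}\label{eq:lambda}
\lambda m\equiv m\pmod\Delta.
\end{equation}
By \eqref{eq:RR},
\[
\delta(t):=\chi_X(\epsilon t)-\chi_S(t)=\gamma(\lambda th_S)-\gamma(th_S).
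\]
Lemma \ref{lem:Hilbert} shows that $\delta$ is a linear combination of the functions $t\mapsto\zeta^t$ with $\Phi(\zeta)=0$. Consequently,
\begin{equation}\label{eq:average}
\sum_{j=0}^{m-3}\Phi_j\,\delta(t+j)=0\qquad(t\in\Z).
\end{equation}
For $-m<t<0$ we have $\delta(t)=\chi_X(\epsilon t)\geq0$, by Proposition \ref{prop:nonnegative}. Take $t=1-m$ in \eqref{eq:average}. Since all $\Phi_j$ are positive, $\delta$ vanishes at $m-2$ consecutive integers. The recurrence \eqref{eq:average} then forces $\delta\equiv0$. Comparing Fourier coefficients gives $\alpha_\zeta=\alpha_{\zeta^\lambda}$ for every root $\zeta$ of $\Phi$.

Suppose that $a>1$, and let $\zeta$ be a primitive $a$-th root of unity. We have shown that
\[
(1-\zeta^b)(1-\zeta^c)=(1-\zeta^{\lambda b})(1-\zeta^{\lambda c}),
\]
and \eqref{eq:lambda} gives $\zeta^b\zeta^c=\zeta^{\lambda b}\zeta^{\lambda c}$. The pairs $\{\zeta^b,\zeta^c\}$ and $\{\zeta^{\lambda b},\zeta^{\lambda c}\}$ thus have the same sum and product, so they coincide. Hence either $\lambda\equiv1\pmod a$, or
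\[
\lambda b\equiv c\quad\text{and}\quad\lambda c\equiv b\pmod a.
\]
In the second case, exchanging the two coordinates is an automorphism of the model $\frac1a(b,c)$. It reverses the exceptional chain and exchanges the strict transforms of the two axes. In $S$ these axes are curves of degrees $b$ and $c$, so their restrictions to the chain represent the components of $bh_S$ and $ch_S$ in the summand $\Z/a$ of $\Lambda^*/\Lambda$. The exchange therefore acts on this summand as multiplication by $\lambda$, and $\lambda^2\equiv1\pmod a$. After composing our identification with it, we have $\lambda\equiv1\pmod a$.

Doing the same for $b$ and $c$, we obtain $h=\epsilon h_S$. By \eqref{eq:gluing} and \eqref{eq:K}, the map that is the identity on $\Lambda$ and sends $v_Y$ to $\epsilon v_M$ is the required isometry.
\end{proof}

\section{Proof of Theorem \ref{thm:descent}}\label{sec:descent}

We argue by descent from an exceptional class of least area. Such classes are a familiar tool in the study of a single symplectic manifold; see \cite{Pinsonnault}. Here the descent alternates between two manifolds, and each half of it is the following lemma.

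\begin{lemma}\label{lem:step}
Let $M$ be a closed symplectic $4$-manifold with $b_1=0$, $b_2^+=1$ and $b_2^-\geq12$, and let $x$ be a positive class. Suppose that $E\in H(M)$ satisfies $E^2=K\cdot E=-1$ and $x\cdot E<0$. Then there is an exceptional class $E'$ with
\[
x\cdot(K-E-E')>0.
\]
\end{lemma}

\begin{proof}
Fix a generic $J$. By Lemma \ref{lem:generic}, $x$ is positive on every nonzero $J$-effective class, so $E$ is not $J$-effective. Since $\chi(E)=1$, Theorem \ref{thm:curves}(a) shows that $K-E$ is $J$-effective. We have
\begin{equation}\label{eq:square}
(K-E)^2=K^2+1=10-b_2^-\leq-2.
\end{equation}
Distinct irreducible curves intersect nonnegatively, so some component $E'$ of $K-E$ has negative square. It is exceptional by Lemma \ref{lem:generic}. The class $K-E-E'$ is $J$-effective, and it is nonzero by \eqref{eq:square}. Hence $x$ is positive on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
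Suppose that $\varphi$ exists, and use it to identify the two lattices. Thus $K_0=K_1=K$ and $x_1=-x_0$.

By Theorem \ref{thm:curves}(b), $M_0$ has an exceptional class. Since $x_0^\perp$ is negative definite, for each $R$ there are only finitely many integral classes $E$ with $E^2=-1$ and $0<x_0\cdot E\leq R$. We may therefore choose an exceptional class $E_0$ of $M_0$ for which $x_0\cdot E_0$ is minimal.

Since $x_1\cdot E_0<0$, Lemma \ref{lem:step} gives an exceptional class $E_1$ of $M_1$ with
\[
x_1\cdot(K-E_0-E_1)>0.
\]
Since $x_0\cdot E_1<0$, the same lemma gives an exceptional class $E_2$ of $M_0$ with
\[
x_0\cdot(K-E_1-E_2)>0.
\]
Adding the two inequalities and using $x_1=-x_0$, we find $x_0\cdot E_2<x_0\cdot E_0$. This contradicts the choice of $E_0$.
\end{proof}

The following consequence holds for arbitrary quotient singularities, with no condition on $H_1(X^0;\Z)$.

\begin{corollary}\label{cor:sign}
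Let $X$ and $X'$ be symplectic $\Q$-homology $\CP^2$'s whose minimal resolutions $M$ and $M'$ have at least twelve exceptional curves. If an isometry $\varphi\colon H(M)\to H(M')$ carries $K$ to $K'$ and $\Lambda$ to $\Lambda'$, then $\varphi(v)=v'$. In particular, $K_X\cdot[\omega]$ and $K_{X'}\cdot[\omega']$ have the same sign.
\end{corollary}

\begin{proof}
We have $\varphi(v)=\pm v'$. Both $v$ and $v'$ are positive by Lemma \ref{lem:v}, so Theorem \ref{thm:descent} excludes the minus sign.
\end{proof}

\begin{example}\label{ex:sharp}
Let $M=\CP^2\#N\overline{\CP}{}^2$ with $N=10$ or $11$, and write $K=-3H+\sum E_i$. The class $x=NH-3\sum E_i$ is represented by a symplectic form with canonical class $K$ \cite{Biran}, and $K\cdot x=0$. Since $K^2\in\{-1,-2\}$, the formula
\[
\varphi(y)=-y+2\,\frac{K\cdot y}{K^2}\,K
\]
defines an integral isometry. It fixes $K$ and sends $x$ to $-x$. Thus Theorem \ref{thm:descent} fails for $b_2^-=10$ and $b_2^-=11$.
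\end{example}

\section{Proof of Theorem \ref{thm:Yau}}\label{sec:Yau}

\subsection{Symplectomorphisms near a chain}
To pass from resolutions back to orbifolds, we need the following standard isotopy statement. We include a proof.

\begin{lemma}\label{lem:germ}
Let $C=C_1\cup\dots\cup C_r$ be a chain of spheres in the toric boundary of a symplectic toric $4$-manifold. Let $\psi$ be a symplectic embedding of a neighborhood of $C$ into this manifold with $\psi(C_i)=C_i$ for all $i$. Then $\psi$ agrees near $C$ with a Hamiltonian diffeomorphism supported in an arbitrarily small neighborhood of $C$.
\end{lemma}

\begin{proof}
Let $o_{i-1}$ and $o_i$ be the fixed points of the torus on $C_i$. We make $\psi$ the identity near $C$ by composing it with Hamiltonian diffeomorphisms that are supported near $C$ and preserve each $C_j$.

First move $\psi(o_0)$ to $o_0$ along $C_1$. In a toric Darboux chart at $o_0$, the maps $u\mapsto\psi(tu)/t$ join the germ of $\psi$ to its derivative. The derivative can be joined to the identity through linear symplectic maps preserving $C_1$. Cutting off the generating Hamiltonians radially makes $\psi$ the identity near $o_0$.

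Suppose that $\psi$ is the identity near $C_1\cup\dots\cup C_{i-1}$ and near $o_{i-1}$. Use toric Darboux coordinates $(z,w)$ centered at $o_i$, in which $C_i=\{w=0\}$ and, if $i<r$, $C_{i+1}=\{z=0\}$. Choose a closed disk $B\subset C_i\setminus\{o_{i-1}\}$ around $o_i$ such that $\psi$ is the identity near $C_i\setminus\operatorname{int}B$. We make four modifications. In each, the Hamiltonians vanish near $\partial B$ and are cut off by a function of $|w|^2$.
\begin{enumerate}
\item The map $\psi|_B$ is generated by Hamiltonians $f_t(z)$ with compact support in $\operatorname{int}B$. If $i<r$, it fixes $0$, and we can take $df_t(0)=0$. We may thus assume that $\psi|_B$ is the identity.
\item Rescaling at $o_i$ as above, through germs that fix $B$ pointwise, makes $\psi$ the identity near $o_i$.
\item The normal derivative of $\psi$ is now a map $B\to Sp(2,\mathbb{R})$ equal to the identity near $0$ and $\partial B$. Since $\pi_2(Sp(2,\mathbb{R}))=0$, it is null-homotopic relative to a neighborhood of $\partial B$, through maps that are constant near $0$. This homotopy is induced by Hamiltonians that are quadratic in $w$ and independent of $z$ near $z=0$. Using them, we make $d\psi$ the identity along $B$. The resulting map is still the identity near $o_i$.
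\item Near $B$, the map $\psi$ is now $C^1$-close to the identity. It has a generating function $f$ that vanishes to third order along $B$, and identically near $o_i$ and $\partial B$. The functions $tf$ give an isotopy to the identity.
\end{enumerate}
Now $\psi$ is the identity near $C_1\cup\dots\cup C_i$, and the lemma follows by induction.
\end{proof}

\subsection{The case of negative canonical class}
We use the following result. A \emph{cycle} is a cyclic configuration of embedded symplectic spheres in which adjacent spheres meet once, transversely and positively, and the others are disjoint.

\begin{theorem}[{\cite[Theorems 1.2 and 1.5]{LMN}}]\label{thm:LMN}
Let $\Gamma$ be a cycle of $n$ spheres with $\omega$-orthogonal intersections in a closed symplectic $4$-manifold. If $\Gamma$ represents $-K$ and $\Gamma^2=12-n$, then $\Gamma$ is the toric boundary of an effective Hamiltonian $T^2$-action.
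\end{theorem}

The next proposition holds for all weights.

\begin{proposition}\label{prop:negative}
Let $X$ be a symplectic $\Q$-homology $\CP^2$ with $H_1(X^0;\Z)=0$ and the same singularity types as $S=\CP(a,b,c)$. If $K_X\cdot[\omega]<0$, then $X$ is symplectomorphic to $S$, up to scale.
\end{proposition}

\begin{proof}
Scale $S$ so that it has the volume of $X$. Identify the singular charts as in Proposition \ref{prop:isometry}, where now $\epsilon=1$. For each weight equal to $1$, also identify a toric chart at the corresponding smooth fixed point of $S$ with a Darboux chart in $X^0$, keeping all charts disjoint.

\smallskip
\emph{Step 1: Choice of resolutions.}
Resolve $S$ minimally and blow up each smooth fixed point of $S$ once. A coordinate curve has positive square in $S$ and passes through two fixed points. Each of them lowers its square by at most $1$, so its strict transform has square at least $-1$. By blowing up further at points where these curves meet the exceptional chains, we obtain a smooth toric surface $\widehat Y$. Its toric boundary consists of three exceptional chains, with union $\widehat D$, and three disjoint $(-1)$-curves $B_1,B_2,B_3$.

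Realize $\widehat Y$ by small symplectic cuts in the three charts, and perform the same cuts on $X$ to obtain $\widehat M\supset\widehat D$. The isometry $\varphi$ extends over the blow-ups, and we use it to identify $H(\widehat Y)$ with $H(\widehat M)$. This identification matches $K$, $v$ and the components of $\widehat D$. It also matches the symplectic classes. Indeed, these have the same values on the components of $\widehat D$ and the same square, and both pair positively with $v$.

\smallskip
\emph{Step 2: Construction of the cycle.}
Choose $J$ on $\widehat M$ so that $\widehat D$ is holomorphic and $J$ is generic outside a closed regular neighborhood of $\widehat D$. Let $A\not\subset\widehat D$ be an irreducible $J$-holomorphic curve. By Lemma \ref{lem:v} we have $v\cdot A>0$. Hence $A$ leaves that neighborhood, and $\chi(A)\geq1$.

On the projective surface $\widehat Y$, the class $v$ is nef and $v\cdot(K-A)=-m-v\cdot A<0$. Thus $h^2(\widehat Y,A)=0$, and the Riemann--Roch theorem gives $h^0(\widehat Y,A)\geq1$. We conclude that the class of every irreducible $J$-holomorphic curve in $\widehat M$ is represented by a nonzero effective divisor on $\widehat Y$.

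We have $\chi(B_j)=1$ and $v\cdot(K-B_j)<0$, so the class $B_j$ is $J$-effective by Theorem \ref{thm:curves}(a). On $\widehat Y$, the only effective divisor in this class is the irreducible curve $B_j$ itself. Hence the class is not a sum of two or more irreducible $J$-holomorphic curves. It is therefore represented by a single curve $B_j'$, which is an embedded sphere by adjunction.

By positivity of intersections, $\Gamma=\widehat D\cup B_1'\cup B_2'\cup B_3'$ is a cycle. After a small isotopy of the $B_j'$, its intersections are $\omega$-orthogonal \cite[Lemma 2.3]{Gompf}. Its components have the same classes as those of the toric boundary of $\widehat Y$, so Theorem \ref{thm:LMN} applies. The squares and areas of the boundary spheres determine the moment polygon up to integral affine equivalence. By Delzant's theorem \cite{Delzant}, there is a symplectomorphism $F\colon\widehat Y\to\widehat M$ matching the components of the two cycles.

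\smallskip
\emph{Step 3: Return to the orbifolds.}
Let $\iota$ be the identification of neighborhoods of $\widehat D$ given by the charts. Applying Lemma \ref{lem:germ} to $F^{-1}\circ\iota$ along each chain, we may assume that $F=\iota$ near $\widehat D$. The manifolds $\widehat Y\setminus\widehat D$ and $\widehat M\setminus\widehat D$ are the complements in $S$ and $X$ of the closed regions removed by the cuts. Near these regions, $F$ agrees with the identification of the charts. It therefore extends over them to a symplectomorphism of orbifolds $S\to X$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:Yau}]
Since $N(a,b,c)\geq12$, Corollary \ref{cor:sign} applies to the isometry of Proposition \ref{prop:isometry} and gives $\epsilon=1$. Thus $K_X\cdot[\omega]<0$, and the first assertion follows from Proposition \ref{prop:negative}.

Now suppose only that $X$ is homeomorphic to $S$. A homeomorphism preserves orientations, since both intersection forms are positive. It matches the singular points, which are exactly the non-manifold points. In particular, $H_1(X^0;\Z)=0$, and the local groups of $X$ are cyclic. Nested cone neighborhoods give oriented topological $h$-cobordisms between corresponding links. The $\rho$-invariant is preserved by such cobordisms, and it determines a lens space up to orientation-preserving isometry; see \cite[Theorem 7.27]{Atiyah-Bott} and \cite[Chapter 14]{Wall}. Hence $X$ and $S$ have the same singularity types, and the first assertion applies.
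\end{proof}

\begin{remark}\label{rmk:density}
Only $O(T^2\log^{10}T)$ triples of weights $a\leq b\leq c\leq T$ have $N(a,b,c)\leq11$. To see this, write $b\equiv qa\pmod c$, and let $[e_1,\dots,e_r]$ be the Hirzebruch--Jung continued fraction of $c/q$. Then $r\leq11$ and $\prod(e_i-1)\leq c\leq T$, which leaves $O(T\log^{10}T)$ pairs $(c,q)$. For each pair there are at most $T$ choices of $a$, and $b$ is then determined. The number of all pairwise relatively prime triples has order $T^3$.
\end{remark}

\section{Proofs of Corollaries \ref{cor:Reeb} and \ref{cor:pinwheel}}\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{cor:Reeb}]
The Reeb flow is a smooth effective circle action with finitely many non-free orbits. Its quotient $X$, with the form induced by $d\alpha$, is a symplectic $\Q$-homology $\CP^2$ homeomorphic to $S=\CP(a,b,c)$. By Theorem \ref{thm:Yau}, we may identify $X$ with $S$ so that the symplectic forms agree up to a positive factor.

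Circle orbibundles over $S$ are classified by $H^2_{\mathrm{orb}}(S;\Z)\cong\Z$. The Gysin sequence shows that the Euler class of $S^5\to S$ is a generator, and its sign is fixed by the curvature $d\alpha$. The same holds for the ellipsoid with the given linear Reeb flow. Hence the two orbibundles are isomorphic, and the factor is $1$. The two contact forms are now connections with the same curvature. They are gauge equivalent because $H^1(S;\mathbb{R})=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pinwheel}]
We use the following facts from \cite{Evans-Smith}. A $(p,q)$-pinwheel has a rational ball neighborhood $B_{p,q}$, and $c_1$ generates $H^2(B_{p,q};\Z)\cong\Z/p$. This neighborhood can be replaced symplectically by a singular point of type $\frac1{p^2}(1,pq-1)$. If the pinwheel occurs in $\CP^2$, then $p$ is a Markov number and $q^2\equiv-9\pmod p$.

Let $X$ and $X'$ be the orbifolds obtained in this way from $Z$ and $\CP^2$. The replacement preserves $K^2=9$ and the sign of $K\cdot[\omega]$. Moreover,
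\[
H_1(X^0;\Z)\cong H^3(Z,B_{p,q};\Z)\cong\operatorname{coker}\bigl(H^2(Z;\Z)\to H^2(B_{p,q};\Z)\bigr)=0,
\]
and likewise for $X'$. In the notation of Section \ref{sec:RR}, we have $\Delta=p^2$, $k'=-3p$ and $k=-3\epsilon p$ with $\epsilon=\pm1$.

Write $h=\epsilon\lambda h'$. As in \eqref{eq:lambda}, we have $3p\lambda\equiv3p\pmod{p^2}$. Markov numbers are not divisible by $3$, so $\lambda=1+pu$ for an integer $u$. By \eqref{eq:RR},
\[
\chi_{X'}(\lambda)-\chi_X(\epsilon)=\frac{(\lambda-1)(\lambda+1+3p)}{2p^2}=\frac up+\frac{u(u+3)}2.
\]
The left side is an integer, so $p$ divides $u$ and $h=\epsilon h'$. By \eqref{eq:gluing} and \eqref{eq:K}, there is an isometry between the lattices of the two resolutions that preserves $K$ and $\Lambda$ and sends $v'$ to $\epsilon v$.

We claim that the exceptional chain has length $N\geq12$. This length is one less than the sum of the partial quotients of the ordinary continued fraction of $p/q$. Hence $p$ is at most the Fibonacci number $F_{N+2}$, and $N\leq11$ would imply $p\leq233$. The Markov numbers with $34<p\leq233$, the solutions of $q^2\equiv-9\pmod p$, and the resulting lengths are
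\[
\begin{array}{c|cccc}
p&89&169&194&233\\ \hline
q&\pm13&\pm41&\pm31&\pm34\\
N&13&16&16&16
\end{array}
\]
This proves the claim.

Corollary \ref{cor:sign} now gives $\epsilon=1$, so $K_Z\cdot[\omega]<0$. Since $b_2(Z)=1$, it follows from \cite{McDuff,Taubes,Liu,Ohta-Ono} that $Z$ is symplectomorphic to $\CP^2$, up to scale.
\end{proof}

\end{document}
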